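\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\wh}{\widehat}
\newcommand{\spann}{\operatorname{span}}
\newcommand{\adj}{\operatorname{adj}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Perturbations without invariant subspaces]
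{Schatten class perturbations of normal operators without invariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a normal operator whose spectrum is a closed Jordan domain, for instance a disk. We prove that every separable symmetrically normed ideal which is not contained in the Hilbert--Schmidt class contains an operator $K$, of arbitrarily small norm, such that $N+K$ has no nontrivial closed invariant subspace. In particular, one can take $K$ in all Schatten classes $\fS_p$, $p>2$, at once.
\end{abstract}

\maketitle

\section{INTRODUCTION}

A basic question of non-selfadjoint spectral theory is whether a small perturbation of a normal operator must have an invariant subspace. If the spectrum lies on a line or on a smooth arc, the answer is affirmative for perturbations in any Schatten class $\fS_p$, $p<\infty$. This goes back to Matsaev, Schwartz and Kitano; see \cite[Chapter 6]{RR}.

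Two-dimensional spectra proved much harder. Pearcy \cite{Pe} asked about rank one perturbations of a diagonal operator whose eigenvalues are dense in the unit disk. Partial answers, under summability conditions, were given in \cite{FJKP,FX,GG1,GG2}. Putinar and Yakubovich \cite{PY} built a functional model for finite rank perturbations and used it to cut the spectrum along curves. They asked for which spectral measures all such perturbations have invariant subspaces. Recently Guo, Jiang, Wang and Zhu \cite{GJWZ} settled both questions: every trace class perturbation of a normal, or even subnormal, operator has an invariant subspace.

It remains to be decided whether the classical theorem for arcs holds in the plane, that is, whether $\fS_1$ can be replaced by $\fS_p$. We know of no published answer for any $1<p<\infty$. Here we show that the answer is negative as soon as one leaves the Hilbert--Schmidt class.

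Hilbert spaces are complex and separable. An operator is \emph{transitive} if it has no nontrivial closed invariant subspace. For a symmetric norming function $\Phi$, let $\fS_\Phi$ be the closure of the finite rank operators in the norm $\|K\|_\Phi=\Phi(s_1(K),s_2(K),\dots)$, where $s_n(K)$ are the singular values.

\begin{theorem}\label{main}
Let $N$ be a normal operator whose spectrum is the closure of a bounded Jordan domain. Suppose that $\fS_\Phi\not\subset\fS_2$. Then for every $\eps>0$ there is $K\in\fS_\Phi$ with $\|K\|_\Phi<\eps$ such that $N+K$ is transitive.
\end{theorem}

\begin{corollary}\label{cor}
For such $N$ and every $\eps>0$ there is a transitive operator $N+K$ with
\[
s_n(K)\le \frac{\eps}{\sqrt{n\log(en)}},\qquad n\ge1 .
\]
In particular, $K\in\fS_p$ for all $p>2$.
\end{corollary}

Indeed, put $w_n=(n\log(en))^{-1/2}$ and $\Phi(s)=\sup_n\sum_{j\le n}s_j/\sum_{j\le n}w_j$ for decreasing $s$. Since $\sum w_n^2=\infty$, this norm does not dominate the Hilbert--Schmidt norm, so $\fS_\Phi\not\subset\fS_2$ by the closed graph theorem. Since $\sum_{j\le n}w_j\le Cnw_n$, we have $s_n(K)\le Cw_n\|K\|_\Phi$.

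No condition is imposed on the spectral measure. The theorem covers Pearcy's diagonal operators, and also multiplication by $z$ on $L^2$ of the area measure of a disk, which is the first example of a dissectible measure in \cite{PY}. It does not decide the range $1<p\le2$.

Let us outline the method. We build nilpotent matrices $A_k$, each of which is close, in an auxiliary norm, to $A_{k-1}\oplus A_{k-1}\oplus0$. The copies of $A_{k-1}$ added in this way stay far from normal. We therefore hide them as the middle entry $C$ of a triangular matrix
\begin{equation}\label{tri}
B=\begin{pmatrix}*&0&0\\ \Gamma&C&0\\ *&\Gamma'&*\end{pmatrix}
\qquad\text{on } F=E\oplus G\oplus\La,
\end{equation}
which is $\Phi$-close to a normal matrix. If a vector $x$ has no component in $E$ and a functional $y$ vanishes on $\La$, then
\begin{equation}\label{semi}
\langle p(B)x,y\rangle=\langle p(C)x_G,y\rangle
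\end{equation}
for all polynomials $p$, where $x_G$ is the component of $x$ in $G$. The main difficulty is to force these two conditions on every pair $x,y$ that comes from an invariant subspace. Thus there are three tasks:
\begin{itemize}
\item To construct the matrices \eqref{tri}. This is possible exactly when $\fS_\Phi\not\subset\fS_2$.
\item To split off everything except two copies of $A_{k-1}$ as a skew direct summand, and to recover that summand by a polynomial which is uniformly small on $\sigma(N)$. This forces the conditions for \eqref{semi}.
\item To prescribe polynomials independently on the two remaining copies, so that a lower bound for $\sup_p|\langle p(A_k)x,y\rangle|$ survives all later steps.
\end{itemize}

The first transitive operator on a Hilbert space was announced in 2026 and is credited to the AI system Claude; see \cite{BDKMP,Conv}, and \cite{Qn} for quasinilpotent and quasidiagonal examples. We know that construction only indirectly, from its use in \cite{CCFH}. The doubling scheme in the third task comes from there. Proposition~\ref{split} and Lemma~\ref{persist} are our reconstruction of it, and we claim no originality for them. Note that a quasinilpotent transitive operator is never a compact perturbation of a normal one, because it would then be compact. We also use Berg's gradual exchange for weighted shifts \cite{Be} (compare Herrero's theorem on normal limits of nilpotents \cite{He}), the shift model of a contraction \cite{SF}, and a matrix version of the ``fans'' of Read \cite{Re,GR}. All of these are proved below in the form we need. Apart from textbook facts, the only quoted result in the proof is Theorem~A of Section~\ref{absence}, and it is not needed when $N$ is diagonal.

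Section~\ref{prelim} states the approximation lemmas. Section~\ref{model} describes the inductive step and defines the operator. The proofs for these two sections occupy Sections~\ref{prooflemmas} and~\ref{proofmodel}. Transitivity is established in Section~\ref{absence}, and Section~\ref{final} lists some open questions.

\section{PRELIMINARIES}\label{prelim}

A \emph{matrix} is an operator on a finite dimensional Hilbert space. Orthogonal sums are denoted by $\oplus$ and algebraic direct sums by $\dotplus$. We write $\langle x,y\rangle$ for the value of a linear functional $y$ at a vector $x$, and $\|p\|_Y$ for the supremum of $|p|$ on $Y$.

We normalize $\Phi$ by $\Phi(1,0,0,\dots)=1$. Recall from \cite[Chapter III]{GK} that
\[
\|K\|\le\|K\|_\Phi\le\|K\|_1,\qquad \|XKY\|_\Phi\le\|X\|\,\|K\|_\Phi\|Y\|.
\]
Recall also Ky Fan's dominance property: if $s$ and $v$ are decreasing nonnegative sequences and $\sum_{j\le k}s_j\le\sum_{j\le k}v_j$ for all $k$, then $\Phi(s)\le\Phi(v)$. The hypothesis $\fS_\Phi\not\subset\fS_2$ will be used through the following consequence.

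\medskip
\begin{enumerate}
\item[(H)] {\bf There are finite sequences $v$ with $\sum v_j^2=1$ and $\Phi(v)$ arbitrarily small.}
\end{enumerate}
\medskip

Put $\Sigma=\sigma(N)=\overline\Omega$, where $\Omega$ is a Jordan domain. Consider the largest disk in $\Omega$ with a given center. After an affine change of variable, we may assume the following.

\medskip
\begin{enumerate}
\item[(J)] {\bf The set $\Sigma$ contains the closed unit disk, and $1\in\partial\Sigma$.}
\end{enumerate}
\medskip

Both conditions are in force until the end of Section~\ref{absence}. We set
\[
\Delta=\{z:|z-\tfrac12|\le\tfrac12\}\subset\Sigma .
\]
Notice that $0\in\partial\Delta$ and $1-\Delta=\Delta$.

A nilpotent matrix $R$ is \emph{unicellular} if it has a single Jordan block. Its invariant subspaces are then nested, and there is one of each dimension. Hence, if $W,W'$ are invariant and $x\notin W$, then
\begin{equation}\label{uni}
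W'\subset\spann\{R^nx:n\ge s\}\qquad\text{whenever }\dim W'\le\dim W+1-s .
\end{equation}

\begin{lemma}\label{graded}
Let $R$ be a nilpotent operator on a finite dimensional space $V$.

(a) Given a chain of invariant subspaces of $R$, there are unicellular nilpotent operators arbitrarily close to $R$ which leave all of them invariant.

(b) Given an invariant subspace $W$, there are Hilbert norms $|\cdot|_t$ on $V$ such that the following quantities tend to $0$ as $t\to0$: the norm of $R$, the norm of each vector of $W$, and the norm of each functional vanishing on $W$.
\end{lemma}

\begin{lemma}\label{peak}
Let $Y$ be a closed Jordan domain, let $\zeta\in\partial Y$, and let $p$ be a polynomial with $p(\zeta)=0$. For all $n\ge1$ and $\eps>0$ there is a polynomial $q$ such that $\|q\|_Y<\eps$ and $(z-\zeta)^n$ divides $q-p$.
\end{lemma}

\begin{lemma}\label{root}
Let $C,Z$ be commuting nilpotent matrices on $V$, and put $d=\dim V$. For every $\eps>0$ there are a Hilbert norm on $J=V^d$, a nilpotent matrix $C'$ on $V\oplus J$ and a polynomial $w$ with $w(0)=0$ such that
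\[
\|C'-C\oplus0\|<\eps,\qquad \|w(C')-Z\oplus0\|<\eps .
\]
If $W\subset V$ is invariant for $C$ and $Z$, then $W\oplus W^d$ is invariant for $C'$.
\end{lemma}

The next two lemmas depend on (H).

\begin{lemma}[Dilation lemma]\label{dilation}
Let $C$ be a nilpotent contraction on a finite dimensional space $G$, and let $\de>0$. There are a nilpotent matrix $B$ of the form \eqref{tri} and a normal matrix $D$ such that $\|B-D\|_\Phi<\de$ and $\sigma(D)$ is a $\de$-dense subset of $\Sigma$.
\end{lemma}

\begin{lemma}[Amplification lemma]\label{amplify}
Let $R$ be a nilpotent matrix on $V$, and let $\eps>0$. There are a nilpotent matrix $R'$ on a space $V\oplus V'$, a normal matrix $D'$ on $V'$ with $\sigma(D')\subset\Delta$, and a polynomial $q$ such that
\[
\|R'-R\oplus D'\|_\Phi<\eps,\qquad \|q(R')-R\oplus0\|<\eps,\qquad \|q\|_\Sigma<\eps .
\]
For each invariant subspace $W$ of $R$ there is $W'\subset V'$ such that $W\oplus W'$ is invariant for $R'$.
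\end{lemma}

These five lemmas are proved in Section~\ref{prooflemmas}.

\section{THE MATRIX MODEL}\label{model}

\begin{definition}
A \emph{model} consists of a nonzero finite dimensional Hilbert space $(H,\|\cdot\|)$, a nilpotent matrix $A$ on $H$, and a second Hilbert norm $|\cdot|$ on $H$ in which $A$ is a contraction.
\end{definition}

We write $\widetilde H$ for $H$ with the second norm. Single bars also denote the norms of functionals and operators on $\widetilde H$. The norm $\|\cdot\|_\Phi$ always refers to the first Hilbert structure.

The inductive step has two halves. The first one creates a second copy of $A$, while adding only an almost normal summand.

\begin{prop}[Doubling]\label{double}
Let $(H,A,|\cdot|)$ be a model, and let $0<\de<1$. There are a finite dimensional Hilbert space $H'=H\oplus F\oplus F^0$, a nilpotent matrix $A'$ and a second Hilbert norm $|\cdot|$ on $H'$, and a finite set $\cQ$ of polynomials bounded by $1$ on $\Sigma$, with the following properties.

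{\rm(i)} One has $\|A'-A\oplus B\oplus D^0\|_\Phi<\de$. Here $D^0$ is normal, $\sigma(D^0)\subset\Delta$, and $B$ is given by Lemma~\ref{dilation}, its middle entry being an orthogonal sum of copies of $A$ acting on $\widetilde H$.

{\rm(ii)} There is an isometric identification
\begin{equation}\label{coord}
\widetilde{H'}=\widetilde H\oplus\widetilde H\oplus V,\qquad V\ne0,
\end{equation}
in which $A'=A\oplus A\oplus R'$ and $|R'|<\de$. The inclusion $H\to H'$ and the projection $P:H'\to H$ along $F\oplus F^0$ have norms at most $1+\de$ with respect to the second norms.

{\rm(iii)} Let $x$ be a vector and $y$ a functional on $H'$ such that $\|x\|,\|y\|\le1$ and $|\langle q(A')x,y\rangle|\le2$ for all $q\in\cQ$. Denote restrictions of $y$ by subscripts, and put
\[
\tau=\max\big(\|x-Px\|,\|y_{F\oplus F^0}\|\big),\qquad c=\min\big(|Px|,|y_H|\big).
\]
Let $x^1,x^2$ and $y^1,y^2$ be the first two components of $x$ and $y$ in \eqref{coord}. If $c\ge\max(4\tau,\de)$, then
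\begin{equation}\label{forced}
\begin{gathered}
\|x_E\|,\ \|y_\La\|<\de,\qquad |x^2|,\ |y^2|<\tau+\de,\\
|x^1-Px|,\ |y^1-y_H|<4\tau^2/c+\de .
\end{gathered}
\end{equation}
\end{prop}

It is essential that the last estimate is quadratic in $\tau$, because these errors will be summed over all steps.

For the second half we rotate the coordinates:
\[
x^\pm=(x^1\pm x^2)/\sqrt2,\qquad y^\pm=(y^1\pm y^2)/\sqrt2 .
\]
This gives another identification of the form \eqref{coord}, in which $A'$ is still $A\oplus A\oplus R'$. We call its first two summands the \emph{plus copy} and the \emph{minus copy}.

\begin{prop}[Splitting]\label{split}
Let $H',A'$ be as above, let $\cP\subset z^2\C[z]$ be finite, and let $\ga>0$. There are a finite dimensional Hilbert space $J$ and a nilpotent matrix $A''$ on $H''=H'\oplus J$ with the following properties. Both norms of $H'$ are extended to $H''$ orthogonally, by the same norm on $J$.

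{\rm(iv)} $\|A''-A'\oplus0\|_\Phi<\ga$ and $|A''-A'\oplus0|<\ga$.

{\rm(v)} For all $p_+,p_-\in\cP$ there is $p\in z^2\C[z]$ with $\|p\|_\Delta\le1$ such that, in the rotated coordinates,
\[
|p(A'')-p_+(A)\oplus p_-(A)\oplus0|<\ga .
\]

{\rm(vi)} There is a finite set $\cP'\subset z^2\C[z]$ of polynomials bounded by $1$ on $\Delta$ such that, for all vectors $x$ and functionals $y$ on $H''$,
\[
|x^+|\,|y^-|\le\max_{p\in\cP'}\Re\langle p(A'')x,y\rangle+\ga\,|x|\,|y| .
\]
\end{prop}

We now define the operator. Fix $0<\eps<1$ and put $\rho=1+\max_\Sigma|z|$. For $p=\sum p_nz^n$ set $[p]=\sum(n+1)|p_n|\rho^n$. If $X,Y$ have norms at most $\rho$, then
\begin{equation}\label{lip}
\|p(X)\|\le[p],\qquad \|p(X)-p(Y)\|\le[p]\,\|X-Y\| .
\end{equation}

Start with $H_0=\C$, $A_0=0$ and equal norms. Suppose that the model $(H_k,A_k,|\cdot|)$ and finite sets $\cP_{j,k}\subset z^2\C[z]$, $1\le j\le k$, have been constructed. Step $k$ is as follows.

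\begin{enumerate}
\item Choose $\de_k>0$ so that
\begin{equation}\label{delta}
\de_k\le2^{-k-5}\eps,\qquad \de_k[p]\le2^{-k-5}
\end{equation}
for each of the finitely many polynomials $p$ selected at earlier steps.
\item Apply Proposition~\ref{double} with $\de=\de_k$. This gives $H_k'$, $A_k'$, $\cQ_k$, $B_k$, $D_k^0$, and the normal matrix $D_k$ which is close to $B_k$. Choose $\kappa_{k+1}\ge1$ so that $\kappa_{k+1}^{-1}\|\cdot\|\le|\cdot|\le\kappa_{k+1}\|\cdot\|$ on $H_k'$.
\item Choose $\ga_{k+1}>0$ so that
\begin{equation}\label{gamma}
\ga_{k+1}\le\de_k,\qquad \ga_{k+1}\kappa_{k+1}^2\le2^{-k-1},\qquad \ga_{k+1}[q]\le\tfrac12\quad(q\in\cQ_k).
\end{equation}
\item Apply Proposition~\ref{split} with $\ga=\ga_{k+1}$ and $\cP=\bigcup_j\cP_{j,k}$. Put $H_{k+1}=H''$, $A_{k+1}=A''$ and $\cP_{k+1,k+1}=\cP'$. For $j\le k$, form $\cP_{j,k+1}$ by selecting one polynomial from (v) for each pair $p_+,p_-\in\cP_{j,k}$.
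\end{enumerate}

By (ii) and (iv),
\begin{equation}\label{twocopies}
|A_{k+1}-A_k\oplus A_k\oplus0|<2\de_k .
\end{equation}
Hence $|A_{k+1}|\le2\sum_{l\le k}\de_l<1$, and we again have a model.

Extend $D_k^0$ by zero to the space $J$ of step $k$. Then $B_k\oplus D_k^0$ acts on $H_{k+1}\ominus H_k$. On the completion $\cH$ of $\bigcup H_k$ in the first norm, put
\[
T_k=A_k\oplus\bigoplus_{l\ge k}(B_l\oplus D_l^0),\qquad
N_0=0\oplus\bigoplus_{l\ge0}(D_l\oplus D_l^0).
\]
The operator $N_0$ is diagonal, and $\sigma(N_0)=\Sigma$. Since $\|T_{k+1}-T_k\|_\Phi<2\de_k$, the limit $T=\lim T_k$ exists, and
\begin{equation}\label{close}
T-N_0\in\fS_\Phi,\qquad \|T-N_0\|_\Phi\le3\sum_k\de_k<\eps/2 .
\end{equation}
The same bound holds for each $T_k$, so all these operators have norms at most $\rho$.

\begin{theorem}\label{transitive}
The operator $T$ is transitive.
\end{theorem}

\section{PROOFS OF THE APPROXIMATION LEMMAS}\label{prooflemmas}

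\begin{proof}[Proof of Lemma~\ref{graded}]
Choose a basis $e_1,\dots,e_n$ such that $Re_j\in\spann\{e_i:i<j\}$ and the given subspaces are spanned by initial segments of the basis. For (a), add to $R$ a small multiple of the operator $e_j\mapsto e_{j-1}$ (with $e_0=0$), so that all entries next to the diagonal become nonzero. For (b), declare the basis orthogonal, with $|e_j|_t=t^{\dim W+1/2-j}$. In the normalized basis, the entry of $R$ in position $(i,j)$, $i<j$, is multiplied by $t^{j-i}$. The three assertions follow.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{peak}]
By Carath\'eodory's theorem on conformal maps, there is a function $g$, continuous on $Y$ and analytic inside, such that $g(\zeta)=1$ and $|g|<1$ elsewhere. Since $p(\zeta)=0$, the functions $p\,(1-(1-g^k)^n)$ tend to zero uniformly on $Y$ as $k\to\infty$. By Mergelyan's theorem, $1-g^k$ is a uniform limit of polynomials $r$ with $r(\zeta)=0$. Take $q=p\,(1-r^n)$ for suitable $k$ and $r$.
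\end{proof}

\begin{proof}[Proof of Lemma~\ref{root}]
Let $\beta>0$. On the space of $V$-valued polynomials of degree at most $d$, let $C'$ be multiplication by $z$, followed by the reduction $z^{d+1}v=\beta Zv$. Put $w(z)=z^{d+1}/\beta$. Then $w(C')$ is $Z$ acting on the coefficients. In particular, $C'$ is nilpotent.

Every element of this space has a unique representation
\[
v+\sum_{j=1}^d(z-C)z^{j-1}v_j,
\]
which identifies the space with $V\oplus V^d$. Since $Z$ commutes with $C$, the operator $w(C')$ acts as $Z$ on each coordinate. The identity $z^d=(z-C)\sum_{j=1}^dz^{j-1}C^{d-j}$ gives
\[
C'(v,v_1,\dots,v_d)=\big(Cv+\beta Zv_d,\ v-C^dv_d,\ v_1-C^{d-1}v_d,\ \dots,\ v_{d-1}-Cv_d\big).
\]
This proves the assertion about $W$.

Let $0<t<1$. The matrices $C,Z$ are simultaneously triangularizable. As in the proof of Lemma~\ref{graded}, there is a Hilbert norm $\|\cdot\|_0$ on $V$ in which both have norm at most $t^d$. After scaling, $\|\cdot\|_0\le\|\cdot\|$. Give $J$ the norm $(\sum t^{2j}\|v_j\|_0^2)^{1/2}$. Then $\|w(C')-Z\oplus0\|\le t$. Every block entry of $C'-C\oplus0$, except the one containing $\beta$, has norm at most $t$. It remains to choose $t$, and then $\beta$, small enough.
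\end{proof}

The next lemma is a form of Berg's exchange argument which is uniform under a family of M\"obius maps. For $n\ge1$ put
\[
\varphi_n(z)=\frac{z+a}{1+az},\qquad a=1-\frac1n .
\]
In particular, $\varphi_1(z)=z$.

\begin{lemma}\label{taper}
For every $\eps>0$ there is an integer $\ell$ with the following property. For all $n,m\ge1$ there are a nilpotent weighted shift $S$ and a normal contraction $U$ on $\C^{2n\ell+m}$ such that
\[
\|\varphi_n(S)-\varphi_n(U)\|_\Phi<\eps .
\]
The weights of $S$ lie in $(0,1]$, and $m$ consecutive weights are equal to $1$. For fixed $n$ and one of any two consecutive values of $m$, we have $-1\in\sigma(U)$.
\end{lemma}

\begin{proof}
Choose $M\ge1$ and $0<\eta<1$ with $18\eta+4/\sqrt M<\eps$. By (H), there is a finite positive sequence whose squares sum to $4M+4$ and whose $\Phi$-norm is less than $\eta$. Round each term down to a power $2^{-s}$, $s\ge1$. For each $s$, discard fewer than $2^s$ terms equal to $2^{-s}$, so that the number of those remaining is divisible by $2^s$. The sum of the squares is still at least $M$. We obtain integers $\ell_1,\dots,\ell_I$ such that
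\[
\sum_i1/\ell_i\ge M,\qquad \Phi(v)<\eta,
\]
where $v$ is the decreasing sequence in which each $1/\ell_i$ is listed $\ell_i$ times. Put
\[
\ell=\sum_i\ell_i,\qquad L_i=n\ell_i,\qquad r_{I+1}=1,\qquad r_i=r_{i+1}e^{-1/L_i}.
\]
Then $r_1\le e^{-M/n}$.

Arrange an orthonormal basis of $\C^{2n\ell+m}$ in a cycle, and divide it into consecutive strings
\[
e_1,\ \dots,\ e_I,\ \text{a plateau of $m$ vectors},\ f_I,\ \dots,\ f_1 .
\]
The string $e_i$ consists of vectors $e_{i,j}$, $0\le j<L_i$, and similarly for $f_i$. We write $e_{i,L_i}$ and $f_{i,L_i}$ for the vectors which follow these strings in the cycle. Let $\wh S$ move each basis vector to the next one, with weight $r_i$ on the strings $e_i,f_i$ and weight $1$ on the plateau. Let $S$ be obtained from $\wh S$ by deleting the step from $f_{1,L_1-1}$ to $e_{1,0}$.

For $0\le j\le L_i$ and $\theta=\pi j/(2L_i)$, set
\[
g_{i,j}=\cos\theta\,e_{i,j}+\sin\theta\,f_{i,j},\qquad
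g'_{i,j}=-\sin\theta\,e_{i,j}+\cos\theta\,f_{i,j}.
\]
Define $U=\wh S$ on the plateau, and
\[
Ug_{i,j}=r_i\,g_{i,j+1},\qquad Ug'_{i,j}=r_{i+1}\,g'_{i,j+1},\qquad 0\le j<L_i .
\]
We have $g_{1,L_1}=g_{1,0}$, and, for $i<I$, $g'_{i,L_i}=-g_{i+1,0}$ and $g_{i+1,L_{i+1}}=g'_{i,0}$. So $U$ is an orthogonal sum of weighted cycles: the string $g_1$, the unions of $g'_i$ with $g_{i+1}$, and the union of $g'_I$ with the plateau. Each cycle has length at least $n$ and weights of constant modulus. Hence $U$ is a normal contraction. The eigenvalues of the last cycle are the roots of $\la^{L_I+m}=-1$, which proves the last assertion of the lemma.

Put $X=\sqrt{1-a^2}\,(1+aS)^{-1}$ and $Y=\sqrt{1-a^2}\,(1+aU)^{-1}$. Then
\[
\varphi_n(S)-\varphi_n(U)=X(S-U)Y,\qquad \|X\|\,\|Y\|\le2n .
\]
If $e$ belongs to the original basis, the vectors $S^je$ are orthogonal, so $\|Xe\|\le1$. If $g$ belongs to the rotated basis, the vectors $U^{*j}g$, $0\le j<n$, are orthogonal, so $\|Y^*g\|\le(1-a^n)^{-1}\le2$.

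The operator $\wh S-U$ vanishes on the plateau. For $j<L_i$, it maps the plane spanned by $e_{i,j},f_{i,j}$ into the plane spanned by $e_{i,j+1},f_{i,j+1}$, with norm at most
\[
\frac{\pi}{2L_i}+r_{i+1}-r_i\le\frac3{L_i}.
\]
The initial planes are mutually orthogonal, and so are the final ones. The Hilbert--Schmidt norm of $X$ on a final plane is at most $\sqrt2$, and that of $Y^*$ on an initial plane is at most $2\sqrt2$. Thus each plane contributes to $X(\wh S-U)Y$ an operator of trace norm at most $12/L_i$.

Divide the planes with index $i$ into $\ell_i$ packets of $n$ planes each. The packets correspond to the terms $v_s$ of $v$. The contribution of the $s$-th packet has trace norm at most $12v_s$. The total contribution of the packets with $s>k$ has operator norm at most $2n\cdot3v_{k+1}/n=6v_{k+1}$. Therefore
\[
\sum_{j\le k}s_j\big(X(\wh S-U)Y\big)\le12\sum_{s\le k}v_s+6kv_{k+1}\le18\sum_{s\le k}v_s ,
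\]
and $\|X(\wh S-U)Y\|_\Phi\le18\eta$.

Finally, $X(\wh S-S)Y$ has rank one and norm at most $2\sqrt2\,r_1\|Xe_{1,0}\|$. Since $\|S^je_{1,0}\|\le r_1^{\min(j,n)}$, we get
\[
r_1^2\|Xe_{1,0}\|^2\le(1-a^2)\frac{r_1^2}{1-r_1^2}+r_1^{2n}
\le\frac{2/n}{e^{2M/n}-1}+e^{-2M}\le\frac2M .
\]
This term is thus at most $4/\sqrt M$, which completes the proof.
\end{proof}

Below, $P_\xi$ is the orthogonal projection onto the line through a unit vector $\xi$.

\begin{lemma}\label{transport}
For every $\eps>0$ there is a pair of matrices $B,D$, with $D$ normal and $\|B-D\|_\Phi<\eps$, of each of the following two kinds.

(a) $B$ is nilpotent, and $\sigma(D)$ is an $\eps$-dense subset of $\Sigma$.

(b) $B-1$ is nilpotent and unicellular, and $0\in\sigma(D)\subset\Delta$.
\end{lemma}

\begin{proof}
(a) Write $\la\to\mu$ if there are matrices $B$ and normal matrices $D$, with $\|B-D\|_\Phi$ arbitrarily small, such that $\sigma(B)=\{\mu\}$ and $\la\in\sigma(D)\subset\Sigma$. This holds if the closed disk with center $\mu$ and radius $|\la-\mu|$ lies in $\Sigma$. Indeed, use Lemma~\ref{taper} with $n=1$ and $-1\in\sigma(U)$, and take $B=\mu+(\mu-\la)S$, $D=\mu+(\mu-\la)U$.

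The relation is transitive. Let $B_1,D_1$ serve for $\la\to\mu$, let $B_2,D_2$ serve for $\mu\to\nu$, and let $D_2\xi=\mu\xi$, $\|\xi\|=1$. Put
\[
B=(B_1-\mu)\otimes P_\xi+1\otimes B_2,\qquad D=(D_1-\mu)\otimes P_\xi+1\otimes D_2 .
\]
Triangularizing $B_1$, we see that $\sigma(B)=\{\nu\}$. The matrix $D$ is the orthogonal sum of $D_1$ and of copies of $D_2|\xi^\perp$. The norm $\|B-D\|_\Phi$ is small if the second pair is chosen after the first one.

Since $\Omega$ is connected, $\la\to0$ for all $\la\in\Omega$. Take an orthogonal sum over a finite subset of $\Omega$ which is $\eps$-dense in $\Sigma$.

(b) Apply Lemma~\ref{taper}, choosing $m\in\{1,2\}$ so that $-1\in\sigma(U)$. Put
\[
B=\frac{1+\varphi_n(S)}2+\frac1{2n},\qquad D=\frac{1+\varphi_n(U)}2 .
\]
Then $B-1=\frac12(1-a^2)S(1+aS)^{-1}$ is nilpotent and unicellular. Since $\varphi_n(-1)=-1$, we have $0\in\sigma(D)\subset\Delta$. Moreover,
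\[
\|B-D\|_\Phi\le\frac\eps2+\frac{\Phi(\mathbf 1_{2n\ell+2})}{2n},
\]
where $\mathbf 1_L$ is the sequence of $L$ ones. Here $\ell$ does not depend on $n$, so it suffices to check that $\Phi(\mathbf 1_L)/L\to0$. By (H), there are finite positive sequences with sum $1$ and arbitrarily small $\Phi$-norm. Each of them dominates $\mathbf 1_L/L$ in the sense of Ky Fan when $L$ is large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{dilation}]
Take $S,U$ from Lemma~\ref{taper}, with $n=1$, $m=\dim G$ and $\|S-U\|_\Phi<\de/(2m)$. Let $u_0,\dots,u_{m-1}$ be the plateau. The compression $S_0$ of $S$ to its span is the unweighted truncated shift. Since $C^m=0$, the map
\[
Wg=\sum_{j<m}u_j\otimes(1-CC^*)^{1/2}C^{*j}g
\]
is an isometry, and $(S_0^*\otimes1)W=WC^*$. Identify $G$ with $WG$. Then $S\otimes1_G$ has the form \eqref{tri}, where $E$ corresponds to the basis vectors preceding the plateau and $\La$ is the orthogonal complement of $E\oplus WG$. It is within $\de/2$ of the normal matrix $U\otimes1_G$, whose spectrum lies in $\Sigma$ by (J). Now add a pair from Lemma~\ref{transport}(a), with $\eps=\de/2$, as an orthogonal summand, and include its space in $E$.
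\end{proof}

\begin{proof}[Proof of Lemma~\ref{amplify}]
We move the spectrum of $R$ to the boundary point $1$, choose $q$ there, and move the spectrum back.

Fix a Hilbert norm $\|\cdot\|_0$ on $V$ in which $R$ has norm less than $\eps/2$. Let $B,D$, acting on $\C^n$, be a pair from Lemma~\ref{transport}(b), and let $\xi\in\ker D$ be a unit vector. Put
\[
\psi(z)=\xi^*\adj(z-B)\,\xi .
\]
The matrix $1-B$ has rank $n-1$, so $\adj(1-B)\ne0$. After conjugating $B$ by a unitary close to the identity, we may assume that $\psi(1)\ne0$.

Write $V_1=V\otimes\C^n=(V\otimes\xi)\oplus(V\otimes\xi^\perp)$. Use the original norm of $V$ in the first summand, which we identify with $V$, and the norm $\|\cdot\|_0$ in the second one. Then $\|R\otimes1-R\oplus0\|<\eps/2$. Put
\[
R_1=R\otimes P_\xi+1\otimes B,\qquad D_1=1\otimes(D|\xi^\perp).
\]
The matrix $D_1$ is normal, and $R_1-R\oplus D_1=1\otimes(B-D)$. The $\Phi$-norm of this difference is at most $C\|B-D\|_\Phi$, where $C$ depends only on $\dim V$ and on the two norms of $V$. So we can make it less than $\eps/2$.

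For scalar $r$, the characteristic polynomial of $B+rP_\xi$ is $(z-1)^n-r\psi(z)$. The Cayley--Hamilton identity for this matrix is a polynomial identity in $r$, so we may substitute $R$ for $r$. This gives
\[
(R_1-1)^n=(R\otimes1)\,\psi(R_1).
\]
Since $R\otimes1$ is nilpotent and commutes with $R_1$, it follows that $\sigma(R_1)=\{1\}$. Hence $\psi(R_1)$ is invertible, and $R\otimes1=q_0(R_1)$ for a polynomial $q_0$ with $q_0(1)=0$. By (J) and Lemma~\ref{peak}, there is a polynomial $q$ with
\[
q(R_1)=R\otimes1,\qquad \|q\|_\Sigma<\eps/2 .
\]

Now take a second pair $B_2,D_2$ from Lemma~\ref{transport}(b), acting on $\C^{n'}$, and a unit vector $\xi'\in\ker D_2$. On the Hilbert tensor product $V_1\otimes\C^{n'}$ put
\[
R'=(R_1-1)\otimes P_{\xi'}+1\otimes(1-B_2).
\]
Triangularizing $R_1$, we see that $R'$ is nilpotent. Identify $V_1$ with $V_1\otimes\xi'$, and let $D_3$ be the restriction of $1\otimes(1-D_2)$ to its orthogonal complement. Then $D_3$ is normal, $\sigma(D_3)\subset\Delta$, and $\|R'-R_1\oplus D_3\|_\Phi$ can be made arbitrarily small. As $q$ is already fixed, we can make both this norm and $\|q(R')-q(R_1)\oplus q(D_3)\|$ less than $\eps/2$. The required estimates follow, with $D'=D_1\oplus D_3$. Finally, $W\otimes\C^n\otimes\C^{n'}$ is invariant for $R'$ and has the form $W\oplus W'$.
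\end{proof}

\section{PROOFS CONCERNING THE MATRIX MODEL}\label{proofmodel}

\begin{proof}[Proof of Proposition~\ref{double}]
Choose $m$ with $2^{1-m}<\de$. Let $G$ be the orthogonal sum of $2m+1$ copies of $\widetilde H$, labelled $a_1,\dots,a_m$, $b_1,\dots,b_m$ and $*$. Let $C$ act as $A$ on each copy. Lemma~\ref{dilation} gives a matrix $B$ on $F=E\oplus G\oplus\La$, with entries $\Gamma,\Gamma'$ as in \eqref{tri}.

\medskip
\emph{Step 1: making the middle entry a direct summand.}
Let $G_0,G_1$ be copies of the vector space $G$. On $\wh H=H\oplus F\oplus G_0\oplus G_1$ define
\[
\wh A(h,f,g_0,g_1)=(Ah,\ Bf+\Gamma'g_1,\ Cg_0+\Gamma f_E,\ Cg_1).
\]
This operator is block triangular with nilpotent diagonal, hence nilpotent. By Lemma~\ref{graded}(b), we can give $G_0$ and $G_1$ Hilbert norms in which $C$ is arbitrarily small. Multiply the first of these norms by a small constant and the second one by a large constant. Then $\Gamma:E\to G_0$ and $\Gamma':G_1\to\La$ are small too, and we can arrange that
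\[
\|\wh A-A\oplus B\oplus0\oplus0\|_\Phi<\de/3 .
\]

Define $\pi:\wh H\to G$ and $\iota:G\to\wh H$ by
\[
\pi(h,f,g_0,g_1)=f_G-g_0,\qquad \iota g=(0,g,0,-g).
\]
One checks that $\pi\wh A=C\pi$, $\wh A\iota=\iota C$ and $\pi\iota=1$. Let $P$ be the orthogonal projection onto $H$. Then $\wh H=H\dotplus\iota G\dotplus Y$ is a decomposition into invariant subspaces, where $Y=\ker P\cap\ker\pi$. The subspace $Y_0=\La\oplus G_1$ of $Y$ is also invariant. Let $x_Y=x-Px-\iota\pi x$. Its components in $E$ and $G_0$ are those of $x$. Hence
\begin{equation}\label{read}
\begin{aligned}
x_Y\in Y_0\ &\Longrightarrow\ x_E=0\ \text{ and }\ \pi x=x_G,\\
y|Y_0=0\ &\Longrightarrow\ y_\La=0\ \text{ and }\ y\iota=y_G .
\end{aligned}
\end{equation}

\medskip
\emph{Step 2: tilting the decomposition.}
For each label $\nu$, let $\pi_\nu:\wh H\to H$ and $\iota_\nu:H\to\wh H$ be the corresponding components of $\pi$ and $\iota$. Put $\al_i=2^{-i}$ and
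\[
\pi^1=P-\sum_i\al_i\pi_{a_i},\qquad \iota^1h=h-\sum_i\al_i\iota_{b_i}h,\qquad
\pi^2=\pi_*,\qquad \iota^2=\iota_* .
\]
Put also $\chi_ih=\iota_{a_i}h+\al_ih$. All these maps intertwine $\wh A$ and $A$. Moreover, $\pi^1\iota^1=\pi^2\iota^2=1$ and $\pi^1\iota^2=\pi^2\iota^1=0$. So $Q=1-\iota^1\pi^1-\iota^2\pi^2$ is an idempotent commuting with $\wh A$. Comparing components, we find
\begin{equation}\label{Q}
Qx=\sum_i\chi_i\pi_{a_i}x+\sum_i\iota_{b_i}\big(\pi_{b_i}x+\al_i\pi^1x\big)+x_Y .
\end{equation}
Its range $W_0$ is the direct sum of $Y$ and the subspaces $\chi_iH$, $\iota_{b_i}H$. For $1\le t\le2m+1$, let $W_t$ be the sum of the members of the list
\[
\chi_1H,\ \dots,\ \chi_mH,\ \iota_{b_m}H,\ \dots,\ \iota_{b_1}H,\ Y_0
\]
from the $t$-th member on, and put $W_{2m+2}=0$. These subspaces form a decreasing invariant chain. By Lemma~\ref{graded}(a), there is a unicellular nilpotent $R$ on $W_0$ which preserves the chain and satisfies $\|(R-\wh A)Q\|_\Phi<\de/3$.

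\medskip
\emph{Step 3: pairs annihilating the powers of $R$.}
Let $x$ be a vector and $y$ a functional on $\wh H$, of norms at most $1$. Define $\tau$ and $c$ as in (iii), with $\wh H$ in place of $H'$. Assume that $c\ge\max(4\tau,\de)$ and
\begin{equation}\label{exact}
\langle R^nQx,y\rangle=0,\qquad 1\le n\le\dim W_0 .
\end{equation}
We claim that \eqref{forced} holds, with $x^s=\pi^sx$ and $y^s=y\iota^s$ for $s=1,2$. Let $t\le2m+1$ be the largest index with $Qx\in W_t$. By \eqref{uni}, $y$ vanishes on $W_{t+1}$.

\emph{Case 1: $t\le m$.} Then $y$ vanishes on $Y_0$ and on all $\iota_{b_i}H$. By \eqref{read}, $y_\La=0$ and $y\iota=y_G$. Thus $y^1=y_H$ and $|y^2|\le\tau$. If $t<m$, then $y$ also vanishes on $\chi_{t+1}H$, that is, $\al_{t+1}y_H=-y\iota_{a_{t+1}}$. This gives $\al_{t+1}c\le\tau$, which excludes $t=0$. So in any event
\[
t\ge1,\qquad \al_t\le\max(2\tau/c,\,2^{-m}).
\]
By \eqref{Q}, $x_Y\in Y_0$ and $\pi_{a_i}x=0$ for $i<t$. Hence $x_E=0$, $\pi x=x_G$, $|x^2|\le\tau$, and
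\[
|x^1-Px|\le\sum_{i\ge t}\al_i\tau\le2\al_t\tau<4\tau^2/c+\de .
\]

\emph{Case 2: $t=2m+1-s$, where $0\le s\le m$.} Then $x_Y\in Y_0$ and all $\pi_{a_i}x$ vanish. Thus $x_E=0$, $\pi x=x_G$, $x^1=Px$ and $|x^2|\le\tau$. If $s<m$, then \eqref{Q} gives $\al_{s+1}Px=-\pi_{b_{s+1}}x$, whence $\al_{s+1}c\le\tau$. As before, $s\ge1$ and $\al_s\le\max(2\tau/c,2^{-m})$. The functional $y$ vanishes on $Y_0$ and on $\iota_{b_i}H$ for $i<s$. Hence $y_\La=0$, $y\iota=y_G$, $|y^2|\le\tau$, and $|y^1-y_H|\le2\al_s\tau<4\tau^2/c+\de$.

This proves the claim. The pairs in the unit balls which satisfy $c\ge\max(4\tau,\de)$ and violate one of the strict inequalities \eqref{forced} form a compact set, and none of them satisfies \eqref{exact}. Therefore there is $\eta>0$ such that the claim remains true when \eqref{exact} is replaced by
\begin{equation}\label{approx}
|\langle R^nQx,y\rangle|\le\eta,\qquad 1\le n\le\dim W_0 .
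\end{equation}

\medskip
\emph{Step 4: amplification.}
Apply Lemma~\ref{amplify} to $R$ on $(W_0,\|\cdot\|)$, with a parameter $\eps'>0$. This gives $R'$ on $V=W_0\oplus V'$, a normal $D'$ and a polynomial $q$. Put
\[
H'=\wh H\oplus V',\qquad F^0=G_0\oplus G_1\oplus V',\qquad D^0=0\oplus0\oplus D'.
\]
Extend $P,\pi^1,\pi^2$ by zero on $V'$. Then $H'=\iota^1H\dotplus\iota^2H\dotplus V$, and we define the nilpotent matrix
\[
A'=\iota^1A\pi^1+\iota^2A\pi^2+R'(Q\oplus1).
\]
Property (i) holds if $\eps'$ is small. Further,
\[
q(A')=\iota^1q(A)\pi^1+\iota^2q(A)\pi^2+q(R')(Q\oplus1),
\]
and $|q(A)|\le\eps'$ by von Neumann's inequality. Hence $\|q(A')-RQ\oplus0\|\to0$ as $\eps'\to0$. Choose $\eps'<\min(1,\eta/4)$ so small that
\[
\|q(A')^n-R^nQ\oplus0\|\le\eta/2,\qquad 1\le n\le\dim W_0,
\]
and let $\cQ$ consist of the polynomials $4q^n/\eta$ for these $n$. They are bounded by $1$ on $\Sigma$. If $x,y$ satisfy the hypotheses of (iii), their components in $\wh H$ satisfy \eqref{approx}, with the same $c$ and with no larger $\tau$. Step 3 now gives \eqref{forced}.

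\medskip
\emph{Step 5: the second norm.}
The map $P$ vanishes on $W_{m+1}$, and $h-\iota^1h\in W_{m+1}$ for all $h\in H$. By Lemma~\ref{amplify}, there is an $R'$-invariant subspace $W=W_{m+1}\oplus W'$ with $W'\subset V'$, and $PW=0$. By Lemma~\ref{graded}(b), there is a Hilbert norm $|\cdot|$ on $V$ such that
\[
|R'|<\de,\qquad |h-\iota^1h|\le\de|h|\quad(h\in H),\qquad |Pv|\le\de|v|\quad(v\in V).
\]
Define the second norm on $H'$ by $|\iota^1h_1+\iota^2h_2+v|^2=|h_1|^2+|h_2|^2+|v|^2$. Since $h=\iota^1h+(h-\iota^1h)$, $P\iota^1=1$ and $P\iota^2=0$, property (ii) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{split}]
We work with the second norm and the rotated coordinates. Apply Lemma~\ref{root} to
\[
C=A'=A\oplus A\oplus R',\qquad Z=A\oplus(-A)\oplus0 .
\]
We obtain $J$, $C'$ and $w$. The dimension of $J$ and the constant of equivalence of the two norms on $H''$ do not depend on the parameter of that lemma. Hence $C'$ satisfies (iv) if this parameter is small.

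For $p_+,p_-\in\cP$, consider the polynomial in two variables
\[
\Psi(z,u)=\frac{p_+(z)}{2z^2}\,u(u+z)+\frac{p_-(z)}{2z^2}\,u(u-z).
\]
We have $\Psi(C\oplus0,Z\oplus0)=p_+(A)\oplus p_-(A)\oplus0$. The finitely many polynomials $\Psi$ are fixed in advance. So, if the parameter is small, $p(z)=\Psi(z,w(z))$ satisfies the estimate in (v), with $C'$ in place of $A''$. Clearly $p\in z^2\C[z]$.

Let $M'$ and $M$ be the $C'$-invariant subspaces which Lemma~\ref{root} associates with the minus copy and with the sum of the minus copy and $V$, respectively. Then $M'\subsetneq M$. By Lemma~\ref{graded}(a), there is a unicellular nilpotent $A''$ which preserves both and is so close to $C'$ that the estimates in (iv) and (v) persist.

Suppose that $x^+\ne0$ and $y^-\ne0$. Then $x\notin M$, and $y$ does not vanish on $M'$. By \eqref{uni} with $s=2$, we have $\langle(A'')^nx,y\rangle\ne0$ for some $n$ with $2\le n\le\dim H''$. By compactness, the largest modulus of these numbers is at least some $\eta>0$ on the set
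\[
|x|=|y|=1,\qquad |x^+|\,|y^-|\ge\ga .
\]
Let $\cP'$ consist of the monomials $\pm2z^n/\eta$ and $\pm2iz^n/\eta$, $2\le n\le\dim H''$. The maximum in (vi) is at least $1$ on this set, and it is always nonnegative. So (vi) follows by homogeneity.

Finally, by Lemma~\ref{peak} with $Y=\Delta$ and $\zeta=0$, we can add a multiple of $z^{\dim H''}$ to each polynomial in (v) and (vi) so that it becomes bounded by $1$ on $\Delta$. This does not change its value at $A''$.
\end{proof}

\section{THE ABSENCE OF INVARIANT SUBSPACES}\label{absence}

We return to the construction of Section~\ref{model}. Each $u\in H_{k+1}$ has two components $u^\pm\in H_k$. The map $\Pi_ku=(u^+,u^-)$ is a contraction from $\widetilde H_{k+1}$ to $\widetilde H_k\otimes\C^2$. For $j\le l$, define contractions
\[
\Pi_{j,l}:\widetilde H_l\to\widetilde H_j\otimes(\C^2)^{\otimes(l-j)},\qquad
\Pi_{j,j}=1,\quad \Pi_{j,l+1}=(\Pi_{j,l}\otimes1)\Pi_l .
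\]
Thus $\Pi_{j,l}u$ is a family of vectors $u_\omega\in H_j$, indexed by words $\omega\in\{+,-\}^{l-j}$. We use the same notation for functionals. For $1\le j\le l$, put
\[
\Theta_{j,l}(u,v)=\sum_{\omega\in\{+,-\}^{l-j}}|u_\omega^+|\,|v_\omega^-| .
\]

\begin{lemma}\label{persist}
For every vector $u$ and every functional $v$ on $H_l$,
\[
\Theta_{j,l}(u,v)\le\max_{p\in\cP_{j,l}}\Re\langle p(A_l)u,v\rangle+\sum_{i=j}^l\ga_i\,|\Pi_{i,l}u|\,|\Pi_{i,l}v| .
\]
Moreover, there are constants $M_j$ such that $|p(A_n)|\le M_j$ whenever $p\in\cP_{j,l}$ and $n\ge l\ge j$.
\end{lemma}

\begin{proof}
For $l=j$ the inequality is (vi). To pass from $l$ to $l+1$, note that
\[
\Theta_{j,l+1}(u,v)=\Theta_{j,l}(u^+,v^+)+\Theta_{j,l}(u^-,v^-).
\]
Apply the induction hypothesis to both terms, and let $p_+,p_-$ attain the two maxima. By (v), the corresponding $p\in\cP_{j,l+1}$ satisfies
\[
\sum_\pm\Re\langle p_\pm(A_l)u^\pm,v^\pm\rangle\le\Re\langle p(A_{l+1})u,v\rangle+\ga_{l+1}|u|\,|v| .
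\]
By the Cauchy--Schwarz inequality, $\sum_\pm|\Pi_{i,l}u^\pm|\,|\Pi_{i,l}v^\pm|\le|\Pi_{i,l+1}u|\,|\Pi_{i,l+1}v|$. This completes the induction.

By (v), the number $\max_{p\in\cP_{j,l}}|p(A_l)|$ increases by at most $\ga_{l+1}$ when $l$ increases by one. So it is bounded in $l$. For $p\in\cP_{j,l}$ and $n\ge l$, we have $p(0)=0$, and \eqref{lip}, \eqref{delta}, \eqref{twocopies} give $|p(A_{n+1})|\le|p(A_n)|+2^{-n-4}$. The second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transitive}]
Suppose that $T$ has a nontrivial closed invariant subspace. Then there are a vector $x$ and a functional $y$ on $\cH$, both of norm one, such that $\langle p(T)x,y\rangle=0$ for all polynomials $p$. Let $x_k,y_k$ be their components in $H_k$. Let $\tau_k$ be the larger of the norms of their components in $H_{k+1}\ominus H_k$. Then $\sum\tau_k^2\le2$.

By (ii), $|x_k|\le(1+\de_k)|x_{k+1}|$ and $|y_k|\le(1+\de_k)|y_{k+1}|$, where each norm is the second norm of the corresponding space. Since $\sum\de_k<\infty$, there is $c>0$ such that
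\[
|x_k|\ge c,\qquad |y_k|\ge c\qquad\text{for all large }k .
\]

\medskip
\emph{Step 1: the estimates \eqref{forced} hold at all late steps.}
Consider
\[
T_k'=A_k'\oplus0\oplus\bigoplus_{l>k}(D_l\oplus D_l^0).
\]
This is the orthogonal sum of $A_k'$ and a normal operator with spectrum in $\Sigma$. As in \eqref{close}, its norm is at most $\rho$, and $\|T-T_k'\|\le\ga_{k+1}+3\sum_{l>k}\de_l$. By \eqref{lip}, \eqref{delta} and \eqref{gamma}, $\|q(T)-q(T_k')\|\le1$ for $q\in\cQ_k$. Since $\|q\|_\Sigma\le1$, the components $x',y'$ of $x,y$ in $H_k'$ satisfy $|\langle q(A_k')x',y'\rangle|\le2$. As $\tau_k,\de_k\to0$, property (iii) applies for all large $k$.

Put $\xi=(1,1)/\sqrt2$ and $\xi'=(1,-1)/\sqrt2$. For large $k$ we obtain
\[
\Pi_kx_{k+1}=(x_k+d_k)\otimes\xi+e_k\otimes\xi',\qquad
|d_k|\le4\tau_k^2/c+\de_k,\quad |e_k|\le\tau_k+\de_k .
\]
By iteration, for large $i$ and $l\ge i$,
\[
\Pi_{i,l}x_l-x_i\otimes\xi^{\otimes(l-i)}
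=\sum_{k=i}^{l-1}\Pi_{i,k}d_k\otimes\xi^{\otimes(l-k)}
+\sum_{k=i}^{l-1}\Pi_{i,k}e_k\otimes\xi'\otimes\xi^{\otimes(l-k-1)} .
\]
The terms of the second sum are mutually orthogonal. Hence
\begin{equation}\label{mart}
|\Pi_{i,l}x_l-x_i\otimes\xi^{\otimes(l-i)}|\le\eta_i:=\sum_{k\ge i}\Big(\frac{4\tau_k^2}c+\de_k\Big)+\Big(\sum_{k\ge i}(\tau_k+\de_k)^2\Big)^{1/2},
\end{equation}
and $\eta_i$ decreases to $0$. The same estimate holds for $y$.

Fix $j$ so large that all of the above holds from the index $j-1$ on, and that
\begin{equation}\label{j}
\eta_{j-1}\le\min(1,c/8),\qquad 2^{3-j}\le c^2/8 .
\end{equation}

\medskip
\emph{Step 2: a lower bound.}
Let $l\ge j$, and let $x_\omega,y_\omega$ be the components of $\Pi_{j,l}x_l$ and $\Pi_{j,l}y_l$. The vectors $x_\omega^+$ form one half of the components of $\Pi_{j-1,l}x_l$. By \eqref{mart} and \eqref{j}, the numerical vector $(|x_\omega^+|/|x_{j-1}|)_\omega$ is within Euclidean distance $1/8$ of the positive constant vector of length $1/\sqrt2$. So is the vector $(|y_\omega^-|/|y_{j-1}|)_\omega$. Their scalar product is at least $\frac12-\frac{\sqrt2}8-\frac1{64}>\frac14$. Therefore
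\[
\Theta_{j,l}(x_l,y_l)\ge c^2/4 .
\]
For $j\le i\le l$, \eqref{mart} also gives $|\Pi_{i,l}x_l|\le\kappa_i+1\le2\kappa_i$, and the same for $y$. By \eqref{gamma}, the error term in Lemma~\ref{persist} is at most $4\sum_{i\ge j}2^{-i}=2^{3-j}$. We conclude that
\begin{equation}\label{lower}
\max_{p\in\cP_{j,l}}|\langle p(A_l)x_l,y_l\rangle|\ge c^2/8\qquad\text{for all }l\ge j .
\end{equation}

\medskip
\emph{Step 3: an upper bound.}
Let $p\in\cP_{j,l}$. By \eqref{lip} and \eqref{delta},
\[
|\langle p(T_l)x,y\rangle|\le\|p(T)-p(T_l)\|\le2\sum_{n\ge l}\de_n[p]\le2^{-l-3}.
\]
We estimate the contributions of the summands of $T_l$ other than $A_l$. That of $D_n^0$ is at most $\tau_n^2$, because $\|p\|_\Delta\le1$. In the space of $B_n$, Step 1 gives $\|x_E\|<\de_n$ and $\|y_\La\|<\de_n$. Deleting these two components changes the contribution of $B_n$ by at most $2\de_n[p]$. After the deletion, \eqref{semi} applies. The middle entry of $B_n$ is an orthogonal sum of copies of $A_n$ on $\widetilde H_n$, so by Lemma~\ref{persist} what remains is at most $M_j\tau_n^2$. Altogether,
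\[
|\langle p(A_l)x_l,y_l\rangle|\le2^{-l-2}+(M_j+1)\sum_{n\ge l}\tau_n^2 .
\]
The right hand side tends to zero as $l\to\infty$. This contradicts \eqref{lower}.
\end{proof}

To pass from $N_0$ to the given operator $N$ we use the following known result. It combines Voiculescu's Weyl--von Neumann theorem for normed ideals \cite[Section 2]{Vo} with the vanishing of the quasicentral modulus proved by Bercovici and Voiculescu \cite{BV}.

\begin{thmA}
Suppose that $\fS_\Phi$ is not contained in the Lorentz ideal $\fS_{2,1}=\{K:\sum s_n(K)n^{-1/2}<\infty\}$. Let $N$ and $N_0$ be normal operators with the same spectrum, which has no isolated points. Then for every $\eps>0$ there is a unitary $W$ such that $WN_0W^*-N\in\fS_\Phi$ and $\|WN_0W^*-N\|_\Phi<\eps$.
\end{thmA}

When both operators are diagonal, this is elementary. Their eigenvalues form two dense sequences in the same perfect set. These can be matched by a back and forth procedure so that the sum of the distances is less than $\eps$.

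\begin{proof}[Proof of Theorem~\ref{main}]
We may assume (J). Since $\fS_{2,1}\subset\fS_2$, Theorem~A applies, and gives a unitary $W$ with $\|WN_0W^*-N\|_\Phi<\eps/2$. Put $K=WTW^*-N$. By \eqref{close}, $K\in\fS_\Phi$ and $\|K\|_\Phi<\eps$. By Theorem~\ref{transitive}, $N+K=WTW^*$ is transitive.
\end{proof}

\section{FINAL REMARKS}\label{final}

The operators $N+K$ of Theorem~\ref{main} are essentially normal, and their spectrum is $\sigma(N)$, since any additional spectral point would be an eigenvalue. They admit no spectral dissection in the sense of \cite{PY}. Moreover, neither $N+K$ nor its adjoint has Bishop's property $(\beta)$. Indeed, by \cite{EP}, an operator with $(\beta)$ whose spectrum has interior points has an invariant subspace.

Together with \cite{GJWZ}, Corollary~\ref{cor} decides the problem for $p=1$ and for $p>2$.

\begin{question}
Does every Hilbert--Schmidt perturbation of a normal operator have a nontrivial invariant subspace? Is this true for perturbations in $\fS_p$, for some $p>1$?
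\end{question}

The present construction stops exactly at $\fS_2$. If $D$ is a normal matrix and $P$ is an orthogonal projection, then $\operatorname{tr}P(D^*D-DD^*)=0$, and hence
\[
\|PD(1-P)\|_2=\|(1-P)DP\|_2 .
\]
If the range of $P$ is invariant for $B$, the right hand side is at most $\|B-D\|_2$. Applying this to $\La$ and $G\oplus\La$ in \eqref{tri}, we see that $G$ almost reduces $D$ when $\|B-D\|_2$ is small. So the conclusion of Lemma~\ref{dilation} can hold in the Hilbert--Schmidt norm only if $C$ is normal, that is, if $C=0$.

Some assumption on $\sigma(N)$ is necessary in Theorem~\ref{main}, as is shown by smooth arcs and by disconnected essential spectra. We have used an interior disk to hide the nilpotent matrices, and a boundary point to amplify them.

\begin{question}
Which compact connected sets are spectra of normal operators having a transitive perturbation of class $\fS_p$, for a given $p>2$? Can such a set have empty interior?
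\end{question}

\begin{question}
Is there a transitive compact perturbation of a selfadjoint operator on a complex Hilbert space?
\end{question}

\end{document}
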